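# De Rham local systems become semistable on covering spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu and Zhu conjectured that a de Rham $p$-adic local system becomes semistable at every classical point after a finite étale cover. We prove this for smooth affinoids of any dimension. For $\mathbb Z_p$-local systems over a finite extension of $\mathbb Q_p$, we prove it for all smooth projective curves, and in rank two for all smooth projective varieties. For every smooth quasi-projective variety we prove Du's version of the conjecture, which allows a de Jong covering. The recent local monodromy theorem of Diao–Moon–Yao and Du is an input, and the new work is geometric. In particular, we show that the absolute Galois group of every analytic point of an affinoid, or of a hyperbolic curve over a $p$-adic local field, injects into the fundamental group.

## 1. Introduction

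Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field of characteristic $p$. Rigid spaces are regarded as adic spaces, and covers and coverings are surjective. A $\mathbb Q_p$-local system $\mathbb L$ is *pointwise semistable* if its stalk at every classical point is a semistable Galois representation.

### 1.1. The problem and previous results

Fontaine's $p$-adic monodromy conjecture says that de Rham representations are potentially semistable. Berger [Be] proved it using the theorem of André, Kedlaya and Mebkhout. Morita [Mo] and Ohkubo [Oh] extended it to imperfect residue fields. For a family of representations, this treats the generic points of the special fibre of a model. For the family as a whole, the expected statement is the following.

**Conjecture 1** (Liu–Zhu [LZ, Remark 1.4]). *A de Rham local system on a smooth rigid variety $X$ becomes pointwise semistable on a finite étale cover of $X$.*

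Extending the base field is not enough [LL]. A morphism $Y\to X$ is a *de Jong covering* if, locally for the Berkovich (overconvergent) topology of $X$, it is a disjoint union of finite étale morphisms [dJ].

**Conjecture 2** (Du; see [Du, Remark 1.3]). *A de Rham $\mathbb Q_p$-local system on a connected smooth rigid space becomes pointwise semistable on a de Jong covering.*

Conjecture 1 was known for special local systems. These include Tate modules of abelian schemes, $\mathbb Z_p$-local systems with a single Hodge–Tate weight [Sh1], and those of finite height on affinoids with semistable reduction [Mn].

For general local systems, Shimizu [Sh2] proved a local statement near classical points. Diao, Moon and Yao [DMY] proved it near every adic point of a curve. They deduced that a de Rham $\mathbb Z_p$-local system on a projective curve becomes semistable on a finite, *possibly ramified*, cover. Du then proved the local statement in all dimensions.

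**Local theorem** ([Du, Theorem 1.4]; for curves, [DMY, Theorem 5.1]). *Let $\mathbb L$ be a de Rham $\mathbb Q_p$-local system on a smooth rigid space $X$ over $K$. Every point of $X$ has an open neighbourhood with a finite étale cover on which $\mathbb L$ is pointwise semistable.*

Both papers point out that their results fall short of Conjecture 1.

### 1.2. New results

**Theorem A.** *Let $\mathbb L$ be a de Rham $\mathbb Q_p$-local system on $X$. In each of the following cases, $\mathbb L$ becomes pointwise semistable on a finite étale cover of $X$.*

1. *$X$ is a smooth affinoid over $K$, of any dimension.*
2. *$[K:\mathbb Q_p]<\infty$ and $X$ is a smooth projective curve. In genus $\le1$ we assume that $\mathbb L$ has a $\mathbb Z_p$-lattice.*
3. *$[K:\mathbb Q_p]<\infty$, $X$ is smooth and projective, $\mathbb L$ has a $\mathbb Z_p$-lattice, and either $\mathbb L$ has rank $\le 2$ or $X$ is a product of curves and abelian varieties.*

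By [GY, Theorem 1.1], a pointwise semistable $\mathbb Z_p$-local system on a space with a semistable model is associated with a log $F$-isocrystal. So, over finite extensions of $\mathbb Q_p$, the cover in the main theorem of [DMY] can be taken étale.

**Theorem B.** *Conjecture 2 holds for every smooth quasi-projective variety over $K$. More generally, it holds for every smooth rigid space that has a quasi-compact immersion into $Q^{\rm an}$ for some quasi-projective $K$-scheme $Q$.*

These theorems rest on two geometric results which involve no $p$-adic Hodge theory. For $x\in X$, let $H(x)$ be the completed residue field and $G_x$ its absolute Galois group. For connected $X$, let $\pi_1(X)$ be the profinite group classifying finite étale covers.

**Theorem C.** *The homomorphism $G_x\to\pi_1(X)$ is injective for every analytic point $x$ in the following cases.*

1. *$X$ is a connected affinoid over $K$.*
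2. *$[K:\mathbb Q_p]<\infty$, $X$ is a hyperbolic curve over $K$, and $\pi_1(X)$ is its algebraic fundamental group.*

Let $\mathcal U\to X$ be a surjective étale morphism of rigid spaces. We say that $Y\to X$ *splits* $\mathcal U$ if every point of $Y$ has an open neighbourhood on which $Y\to X$ factors through $\mathcal U$.

**Theorem D.** *Let $\mathcal U\to X$ be surjective and étale.*

1. *If $X$ is an affinoid, or a projective hyperbolic curve over a finite extension of $\mathbb Q_p$, then a finite étale cover of $X$ splits $\mathcal U$.*
2. *If $X$ has a quasi-compact immersion into $Q^{\rm an}$ with $Q$ quasi-projective, then a de Jong covering of $X$ splits $\mathcal U$.*

### 1.3. Scope and sources

We do not prove the conjectures in full generality. In particular, we do not obtain finite covers for general projective varieties in rank $\ge3$, for projective curves when the residue field is infinite, or for non-quasi-compact spaces. Theorem B gives a de Jong covering in these cases whenever $X$ is quasi-projective.

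The proofs use two results from preprints. One is the local theorem. The other, needed for hyperbolic curves, is the resolution of nonsingularities of Mochizuki–Tsujimura [MT], which extends work of Tamagawa and Lepage [Le].

The perturbation by $p$-th powers in Lemma 3.1 adapts a device of Kedlaya [Ke] and Achinger [Ac, Proposition 6.10]. Here we use it while retaining a prescribed sheet of the original map. Lemma 5.1 is a weak form of the main theorem of [OA]. Using cycles in reduction graphs to produce $\mu_{p^n}$-torsors is an idea found in [Le].

## 2. Splitting étale covers

Points of $X$ may have any rank. The field $H(x)$ is that of the rank one generization of $x$, and we give it the corresponding absolute value.

Let $Y\to X$ be finite étale and $E/H(x)$ finite Galois. We say that $Y$ *dominates $E$ at $x$* if $E$ embeds over $H(x)$ into $H(y)$ for every $y$ above $x$. Equivalently, every $g\in G_x$ with a fixed point in the geometric fibre $Y_{\bar x}$ acts trivially on $E$. For connected $X$, Galois theory gives:

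> $(\ast)$ The map $G_x\to\pi_1(X)$ is injective if and only if every finite Galois extension of $H(x)$ is dominated at $x$ by a finite étale cover of $X$.

**Lemma 2.1.** *Let $\mathcal U\to X$ be surjective and étale, and let $x\in X$. There is a finite Galois extension $E_x/H(x)$ such that any finite étale $Y\to X$ dominating $E_x$ at $x$ splits $\mathcal U$ over an open neighbourhood of $x$.*

*Proof.* Choose $u\in\mathcal U$ above $x$. After shrinking around $u$ and $x$, we may assume that $\mathcal U$ is open in a finite étale $X$-space $\mathcal U'$ [Hu, Lemma 2.2.8]. Let $E_x$ split the finite étale $H(x)$-algebra defined by $\mathcal U'$.

Let $y\in Y$ lie above $x$. Then $\mathcal U'\times_XY$ is trivial over $H(y)$, and hence over a neighbourhood of $y$ (see [KL, §§2.4, 2.6]). One of its local sections sends $y$ to a point above $u$, so it lands in $\mathcal U\times_XY$ near $y$. This holds for every $y$ above $x$, and $Y\to X$ is a closed map. The lemma follows. ∎

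**Corollary 2.2.** *Theorem C implies Theorem D(1).*

*Proof.* We may assume that $X$ is connected. By $(\ast)$ and Lemma 2.1, each $x$ has a neighbourhood over which $\mathcal U$ is split by a finite étale cover of all of $X$. Finitely many of these neighbourhoods cover $X$. Take the fibre product of the corresponding covers. ∎

## 3. Affinoids

In this section $X$ is a connected affinoid with algebra $A$.

### 3.1. A perturbation lemma

**Lemma 3.1.** *Let $U$ be an affine $A$-scheme with an étale map $f:U\to\mathbb A^n_A$ and a finite map $h:U\to\mathbb A^n_A$. There is $c\in K^\times$ with the following properties.*

*(a) For every sufficiently large power $N$ of $p$, the space*
$$Y_N=\{\,|h_i|\le1,\quad f_i+c\,h_i^N=0\quad(1\le i\le n)\,\}\subset U^{\rm an}$$
*is finite étale over $X$.*

*(b) Let $R$ be a Banach $A$-algebra, and let $u\in U(R)$ satisfy $f(u)=0$ and $\|h_i(u)\|<1$ for all $i$. For all sufficiently large powers $N$ of $p$ there are points $u_N\in Y_N(R)$, and these can be chosen to converge to $u$.*

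The condition on $h(u)$ can always be arranged by first multiplying $h$ by a small element of $K^\times$.

*Proof.* (a) The space $W=\{|h_i|\le 1\ \text{for all } i\}$ is an affinoid. Via $h$ it is finite over the relative closed unit polydisc $D^n_X$. Choose $c$ such that $|f_i/c|_{\sup}<1$ on $W$ for all $i$, and put
$$g=(h_i^N+f_i/c)_i:W\to D^n_X.$$
The map $g$ has the same reduction as the finite map $(h_i^N)_i$. A map of affinoids is finite if and only if its reduction is finite [BGR, 6.3.5, Theorem 1]. So $g$ is finite.

Since $f$ is étale, $W$ is smooth over $X$ and the $df_j$ form a basis of $\Omega^1_{W/X}$. Write $dh_i=\sum_j m_{ij}\,df_j$. Then
$$c\,dg_i=df_i+cNh_i^{N-1}\sum_j m_{ij}\,df_j.$$
Once $|cN|\max|m_{ij}|_{\sup}<1$, the $dg_i$ also form a basis, so $g$ is étale. The space $Y_N$ is the pullback of $g$ along the zero section.

(b) The implicit function theorem for $f$ gives $\delta\in|K^\times|$ and a point
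$$s\in U(R\langle w_1/\delta,\dots,w_n/\delta\rangle),\qquad f(s)=w,\quad s(0)=u.$$
After shrinking $\delta$, all the series $h_i(s)$ have Gauss norm at most some $\theta<1$.

Suppose that $|c|\theta^N<\delta$. Then $w\mapsto(-c\,h_i(s(w))^N)_i$ maps the ball $\|w\|\le\delta$ in $R^n$ to itself, with Lipschitz constant at most $|c|\theta^N/\delta<1$. Its fixed point $w_N$ satisfies $\|w_N\|\le|c|\theta^N$. Thus $u_N=s(w_N)$ lies in $Y_N(R)$ and tends to $u$. ∎

### 3.2. Values of units on finite étale covers

**Proposition 3.2.** *Let $x\in X$ and let $E/H(x)$ be finite. Let $\Lambda_E$ be the set of values $a(y)$, where $X_1\to X$ is finite étale, $a\in\mathcal O(X_1)^\times$, and $y\in X_1(E)$ lies over $x$. Then $\Lambda_E$ is dense in $E^\times$.*

*Proof.* Fibre products show that $\Lambda_E$ is a subgroup of $E^\times$, so its closure is also a subgroup. Let $A_x$ be the image of $A$ in $H(x)$. Its fraction field $H_0$ is dense in $H(x)$.

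Every element of $E^\times$ is a simple root of its minimal polynomial over $H(x)$. Perturbing the coefficients and applying Hensel's lemma shows that the elements algebraic over $H_0$ are dense in $E^\times$. By clearing denominators, such an element can be written as $\tau/q$, where $0\ne q\in A_x$ and $\tau$ is a simple root of a monic polynomial over $A_x$. Also, $q$ is a simple root of $T-q$.

It therefore suffices to approximate a nonzero simple root $\tau\in E$ of the image of a polynomial
$$T^d+b_1T^{d-1}+\dots+b_d\in A[T].$$
Put $P_z(T)=T^d+z_1T^{d-1}+\dots+z_d$ and
$$U_0=\operatorname{Spec}\,K[z_1,\dots,z_d,T,1/(TP_z'(T))]/(P_z(T)).$$
This affine scheme is étale over $\mathbb A^d_K$ via $z$. By Noether normalization it also has a finite map $h$ to $\mathbb A^d_K$.

Rescale $h$, and apply Lemma 3.1 with $U=U_0\otimes_KA$, $f=z-b$, $R=E$ and $u=(b(x),\tau)$. The function $T$ is a unit on each $Y_N$, and $T(u_N)\to\tau$. ∎

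*Proof of Theorem C(1).* An element of $\ker(G_x\to\pi_1(X))$ fixes every geometric point over $x$ of every finite étale $X$-space. So it fixes $\Lambda_E$ pointwise for every finite extension $E\subset\overline{H(x)}$. It is an isometry, so it is the identity by Proposition 3.2. ∎

### 3.3. Covers with a prescribed section

The following refinement will allow us to impose infinitely many local conditions at once.

**Proposition 3.3.** *Let $Z\subset X$ be a nonempty affinoid open and $x\in X$ a rank one point. Suppose that some $e\in A$ satisfies $|e(x)|>\sup_Z|e|$. Then every finite Galois extension $E/H(x)$ is dominated at $x$ by a finite étale cover $Y\to X$ that has a section over $Z$.*

*Proof.* We claim that for each $g\in G_x\setminus\{1\}$ there is a finite étale $Y_g\to X$ which has a section over $Z$ and for which $g$ has no fixed point in $(Y_g)_{\bar x}$.

The claim suffices. Having no fixed point in a given finite $G_x$-set is an open condition on $g$, and the set of $g$ acting nontrivially on $E$ is compact. So a finite fibre product of the $Y_g$ dominates $E$ at $x$. It has a section over $Z$, and it is therefore surjective because $X$ is connected.

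*Step 1: a unit which is not a power.* The field $H(x)$ contains $\mathbb Q_p$, so it is not formally real. By the Artin–Schreier theorem, $G_x$ is torsion-free. The closed subgroup generated by $g$ therefore contains a subgroup $\Gamma\cong\mathbb Z_\ell$ for some prime $\ell$, possibly equal to $p$. Shrink $\Gamma$ so that its fixed field $F\subset\overline{H(x)}$ contains $\mu_{2\ell}$.

By Kummer theory, some $\tau\in F^\times$ is not an $\ell$-th power in $F$. The $\ell$-th powers form an open subgroup of $H(x)(\tau)^\times$. Proposition 3.2 thus gives a finite étale $X_1\to X$, a unit $a$ of $A_1=\mathcal O(X_1)$, and an $F$-point $y_1$ of $X_1$ over $x$, such that
$$\alpha=a(y_1)\notin F^{\times\ell}.$$

*Step 2: a curve whose $F$-points are bounded.* Put
$$U=\operatorname{Spec}A_1[T,S]/\big((1-aT^\ell)S^\ell-1\big).$$
The map $T:U\to\mathbb A^1_{A_1}$ is étale. The map $h=T+S$ is finite: substituting $T=h-S$ gives an equation of degree $2\ell$ in $S$ whose leading coefficient $\pm a$ is a unit.

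Choose $\eta\in(0,1)$ such that $1+z\in F^{\times\ell}$ whenever $z\in F$ and $|z|<\eta$. Suppose that $(T,S)\in F^2$ satisfies $(1-\alpha T^\ell)S^\ell=1$.

- If $|\alpha T^\ell|>\eta^{-1}$, the identity $S^{-\ell}=-\alpha T^\ell\big(1-(\alpha T^\ell)^{-1}\big)$ makes $\alpha$ an $\ell$-th power, since $-1$ is one.
- If $|S^\ell|>\eta^{-1}$, the identity $\alpha T^\ell=1-S^{-\ell}$ makes $\alpha$ an $\ell$-th power.

Both cases are impossible. So there is $\rho>0$ such that $|T|,|S|\le\rho$ for all solutions in $F^2$.

*Step 3: a cover of $X_1$.* Let $Z_1\subset X_1$ be the preimage of $Z$, and let $R=\mathcal O(Z_1)$. For each $M$, choose $\lambda_M\in K^\times$ with
$$\rho<|\lambda_Me(x)^M|\le\rho/|p|.$$
The spectral radius of $e$ in $R$ is less than $|e(x)|$, so $\lambda_Me^M\to0$ in $R$. Fix $M$ so large that, with $b=\lambda_Me^M$, the binomial series $(1-ab^\ell)^{-1/\ell}$ converges in $R$. We obtain a point
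$$u=\big(b,(1-ab^\ell)^{-1/\ell}\big)\in U(R).$$

Choose $\varepsilon\in K^\times$ with $\|\varepsilon h(u)\|<1$ and $|\varepsilon|\rho<1$. Apply Lemma 3.1 over $X_1$ to the maps $T-b$ and $\varepsilon h$; that lemma does not use connectedness of the base. For large $N$ we get a finite étale $Y_N\to X_1$ with a section over $Z_1$.

An $F$-point of $Y_N$ above $y_1$ would satisfy
$$\rho<|b(x)|=\big|T+c\,\varepsilon^N(T+S)^N\big|\le\max\{\rho,\ |c|(|\varepsilon|\rho)^N\}.$$
This is impossible for large $N$. Fix such an $N$. Then $\Gamma$ has no fixed point in the geometric fibre $(Y_N)_{y_1}$.

*Step 4: Weil restriction.* Let $Y_g$ be the Weil restriction of $Y_N$ along $X_1\to X$. It is finite étale over $X$, it has a section over $Z$, and
$$(Y_g)_{\bar x}=\prod_{y\in(X_1)_{\bar x}}(Y_N)_y.$$
Projection to the factor $y_1$ is $\Gamma$-equivariant. So $\Gamma$ has no fixed point in this product, and neither does $g$. ∎

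## 4. De Jong coverings

Call a surjective morphism a *strong covering* if, over every quasi-compact open of the base, it is a disjoint union of finite étale morphisms. Strong coverings and de Jong coverings are both stable under base change.

Suppose that $Y'\to Q^{\rm an}$ is a de Jong covering and $Y\to Y'$ is a strong covering. Then $Y\to Q^{\rm an}$ is a de Jong covering. Indeed, each Berkovich point of $Q^{\rm an}$ has an affinoid neighbourhood $V$ with $Y'_V=\coprod V_i$, where each $V_i$ is finite étale over $V$ and hence quasi-compact.

Write $\mathbb D^n$ for the open unit polydisc.

**Proposition 4.1.** *Let $X\to\mathbb D^n$ be a quasi-compact immersion, and let $\mathcal U\to X$ be surjective and étale. There is a strong covering $Y\to\mathbb D^n$ whose restriction to $X$ splits $\mathcal U$.*

*Proof.* Let $D$ be the closed unit polydisc, with coordinates $z_i$. Choose radii $r_1<r_2<\cdots$ in $p^{\mathbb Q}$ tending to $1$, and let $D_j$ be the closed polydisc of radius $r_j$. The quasi-compact opens
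$$S_0=X\cap D_2,\qquad S_j=X\cap D_{j+2}\cap\{\max_i|z_i|\ge r_{j+1}\}\quad(j\ge1)$$
cover $X$. For $x\in X$, the field $H(x)$ is the same whether computed on $X$ or on $D$. Let $E_x$ be as in Lemma 2.1.

Let $j\ge1$ and $x\in S_j$. Some coordinate has absolute value greater than $r_j$ at the rank one generization of $x$. By Proposition 3.3, $E_x$ is dominated at $x$ by a finite étale cover of $D$ with a section over $D_j$.

Now use Lemma 2.1, the quasi-compactness of $S_j$, and a fibre product. We obtain a finite étale cover $Y_j\to D$ which splits $\mathcal U$ over $S_j$ and has a section $s_j$ over $D_j$. In the same way, Theorem C(1) gives a finite étale cover $Y_0\to D$ which splits $\mathcal U$ over $S_0$.

We form a restricted product of the $Y_j$. Put
$$P_k=(Y_0\times_D\cdots\times_DY_k)|_{D_{k+1}}.$$
The section $s_{k+1}$ identifies $P_k$ with an open and closed subspace of $P_{k+1}|_{D_{k+1}}$. Let $Y=\bigcup_kP_k$, glued along these open immersions. It surjects onto $\mathbb D^n$.

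For fixed $j$, the space $Y|_{D_j}$ is the increasing union of the finite étale $D_j$-spaces $P_k|_{D_j}$ for $k\ge j$. Each is open and closed in the next. So $Y|_{D_j}$ is a disjoint union of finite étale $D_j$-spaces, and $Y$ is a strong covering. Finally, $Y$ maps to every $Y_j$, so it splits $\mathcal U$ over every $S_j$. ∎

**Lemma 4.2.** *For every quasi-projective $K$-scheme $Q$, there is a de Jong covering $\widetilde Q\to Q^{\rm an}$ such that $\widetilde Q$ is a closed analytic subspace of an open unit polydisc.*

*Proof.* We use two known coverings.

The first is the Gross–Hopkins period map $\Phi:\mathbb D^n\to\mathbb P^{n,\rm an}$. It is defined over $\mathbb Q_p$ by $n+1$ functions without a common zero, and it is étale and surjective [GH, §23]. It is a de Jong covering by [dJ, §7].

This last property can be checked over $\mathbb C_p$. Indeed, the neighbourhoods involved can be chosen defined over finite extensions of $\mathbb Q_p$, a connected rigid space has finitely many geometric components, and the property descends along finite étale covers [dJ, Lemma 2.3].

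The second covering is $z\mapsto w=\log(1+z)$, from $\mathbb D^1$ to $\mathbb A^{1,\rm an}$. This is a strong covering. Over a bounded disc, its source is the increasing union, for large $k$, of the finite étale covers $(1+z)^{p^k}=\exp(p^kw)$.

Choose a projective compactification $\overline Q$ in which $Q$ is the complement of an effective Cartier divisor $B$. Write $\mathcal O(B)=M_1\otimes M_2^{-1}$ with $M_1$ and $M_2$ very ample, and use these bundles to embed $\overline Q$ in $\mathbb P^{n_1}\times\mathbb P^{n_2}$. Let $Q'\subset\mathbb D^{n_1+n_2}$ be its preimage under the de Jong covering $\Phi\times\Phi$.

Both $M_i$ become trivial on $Q'$. So the preimage of $Q^{\rm an}$ is $\{s\ne0\}$ for some $s\in\mathcal O(Q')$. Put
$$\widetilde Q=\{(q,z)\in Q'\times\mathbb D^1:\ s(q)\log(1+z)=1\}.$$
This is closed in $\mathbb D^{n_1+n_2+1}$. It is the pullback of the logarithm along $1/s$, so it is a strong covering of $\{s\neq0\}$. Hence it is a de Jong covering of $Q^{\rm an}$. ∎

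*Proof of Theorem D(2).* Take $\widetilde Q\subset\mathbb D^n$ as in Lemma 4.2. The map $X\times_{Q^{\rm an}}\widetilde Q\to\mathbb D^n$ is a quasi-compact immersion. Apply Proposition 4.1 to it and to the pullback of $\mathcal U$, obtaining $Y\to\mathbb D^n$. Then $Y\times_{\mathbb D^n}\widetilde Q\to Q^{\rm an}$ is a de Jong covering, and its restriction to $X$ splits $\mathcal U$. ∎

## 5. Hyperbolic curves

Until §5.3, $X$ is a smooth projective connected curve of genus $\ge2$ over $\overline{\mathbb Q}_p$, regarded as a Berkovich space over $\mathbb C_p$. Its finite étale analytic covers are algebraic, by GAGA. Discs have radii in $p^{\mathbb Q}$ and lie inside larger coordinate discs.

We will realize a given extension of $H(x)$ by a ramified cover, and then remove the ramification by gluing. The main step is to show that étale covers of $X$ split Kummer covers of small annuli, including those of degree divisible by $p$.

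### 5.1. Kummer covers of small annuli

We use the following form of [MT, Theorem A]; see the alternative formulation preceding that theorem, and [OA, §2].

**Resolution of nonsingularities.** *Let $\xi$ be a closed point of the special fibre of a proper flat normal model of $X$ over the integers of a finite extension of $\mathbb Q_p$. After a further finite extension, there is a connected finite étale cover whose stable model maps to the given model and has a component of positive geometric genus mapping to $\xi$.*

Every open disc $V\subset X$ contains the tube of such a point $\xi$. So some connected finite étale cover of $X$ has a type 2 point of positive genus above $V$.

**Lemma 5.1.** *Let $V\subset X$ be an open disc, and let $\Omega\subset X$ be a nonempty open set disjoint from $V$. There is a connected finite étale cover of $X$ on which the preimage of $\Omega$ is disconnected.*

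*Proof.* Choose a connected finite étale $X_0\to X$ with a point $v$ of positive genus above $V$. Let $\zeta$ be the boundary point of $V$. Choose a semistable model of $X_0$ with smooth components whose vertices include $v$ and all points above $\zeta$. Let $C_v$ be the component of the special fibre corresponding to $v$, and let $C'$ be the union of the other components.

Since $C_v$ has positive genus, it has a connected étale cover of prime degree $\ell\ne p$. Glue this to the trivial cover of $C'$ of degree $\ell$, and lift the result to the model. On generic fibres we get a finite étale cover $X_0'\to X_0$. It is connected because $v$ has only one preimage, and it is trivial over the tube of $C'$.

The complement of this tube is a connected affinoid which contains $v$ and no point above $\zeta$. It therefore maps into $V$. So $X_0'\to X_0$ is trivial of degree $\ell$ over the preimage of $\Omega$. ∎

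**Proposition 5.2.** *Let $b\in X(\mathbb C_p)$, let $t$ be a local parameter at $b$, and let $m\ge1$. Inside any given coordinate disc around $b$ there is an annulus $A_0=\{r'<|t|<r\}$ with the following property: for some finite étale cover $X'\to X$, the function $t$ is an $m$-th power on the preimage of $A_0$.*

*Proof.* Choose a connected finite étale cover of $X$ of degree greater than one. Inside the given disc, choose an open disc $B$ around $b$ over which this cover is trivial. Rescale $t$ so that $B=\{|t|<1\}$. All inequalities in $t$ below define subsets of $B$.

Choose $\eta\in p^{\mathbb Q}$ with $\eta<1$ such that the series $(1+z)^{1/m}$ converges for $|z|\le\eta$. Put
$$\Omega=X\setminus\{|t|\le\eta^5\},\qquad A=B\cap\Omega=\{\eta^5<|t|<1\},\qquad A_0=\{\eta^3<|t|<\eta^2\}.$$
Write $[t]\in H^1(A_0,\mu_m)$ for the Kummer class of $t$.

*Step 1: every class in $H^1(A,\mu_m)$ restricts to a multiple of $[t]$ on $A_0$.* The closed annulus $A_1=\{\eta^4\le|t|\le\eta\}$ has trivial Picard group. So on $A_1$ the class comes from a unit, which we can write as $\lambda t^j(1+\varphi)$. Here $\lambda\in\mathbb C_p^\times$, and $\varphi$ is a Laurent series with no constant term and with $|\varphi|_{\sup}<1$ on $A_1$. On $A_0$, every term of $\varphi$ has absolute value less than $\eta$. Hence $\lambda(1+\varphi)$ is an $m$-th power on $A_0$.

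*Step 2: a cycle passing through $A$.* By Lemma 5.1 and the choice of $B$, there is a connected finite étale Galois cover $\pi:X_1\to X$ for which both $\pi^{-1}B$ and $\pi^{-1}\Omega$ are disconnected.

Form the bipartite graph whose vertices are the components of $\pi^{-1}B$ and of $\pi^{-1}\Omega$, and whose edges are the components of $\pi^{-1}A$. It is finite and connected. Since $B$ and $\Omega$ are connected, the Galois group acts transitively on each of the two classes of vertices.

If the graph were a tree, it would have a leaf. All vertices in the class of that leaf would then be leaves, and connectedness would force the other class to have just one vertex. But both classes have at least two vertices. So some edge $R\subset\pi^{-1}A$ lies on a simple cycle.

*Step 3: a trace class of order $m$.* Let $\partial$ denote the Mayer–Vietoris boundary maps for $X=B\cup\Omega$ and for its pullback to $X_1$. Let $1_R\in H^0(\pi^{-1}A,\mathbb Z/m)$ be the characteristic function of $R$. The class
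$$\theta=\partial(1_R)\in H^1(X_1,\mathbb Z/m)$$
has order $m$. Indeed, if $k\theta=0$, then $k\cdot1_R$ is a coboundary on the graph, and summing with signs around the cycle gives $k\equiv0\pmod m$.

For a proper curve, analytic and algebraic étale cohomology agree for all finite coefficients, including $p$-torsion coefficients [Bk, §7.1]. So algebraic Poincaré duality provides $\kappa\in H^1(X_1,\mu_m)$ such that $\theta\cup\kappa$ generates $H^2(X_1,\mu_m)\cong\mathbb Z/m$. Put
$$\kappa_R=1_R\cup\kappa|_{\pi^{-1}A},\qquad\gamma=\operatorname{Tr}_\pi(\kappa_R)\in H^1(A,\mu_m).$$
Then $\partial\kappa_R=\pm\theta\cup\kappa$. The trace comes from a map of sheaves $\pi_*\mu_m\to\mu_m$, so it commutes with $\partial$. It is an isomorphism on $H^2$, because the norm of a line bundle has the same degree as the bundle. Hence $\partial\gamma$ has order $m$.

The open cover
$$X=\{|t|<\eta^2\}\cup\big(X\setminus\{|t|\le\eta^3\}\big)$$
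refines $X=B\cup\Omega$ and has intersection $A_0$. Its boundary map sends $\gamma|_{A_0}$ to $\partial\gamma$. Thus $\gamma|_{A_0}$ has order $m$. By Step 1,
$$\gamma|_{A_0}=j[t]\qquad\text{with } j\in(\mathbb Z/m)^\times.$$

*Step 4: killing the trace class.* Choose a connected finite étale Galois cover $X'\to X$ which factors through $X_1$ and on which $\kappa$ vanishes. Any two $X$-morphisms $\phi:X'\to X_1$ differ by an automorphism of $X'$, so $\phi^*\kappa=0$ for all of them.

The space $X'\times_XX_1$ is a disjoint union of copies of $X'$ indexed by these $\phi$. By base change for the trace, the pullback of $\gamma$ to the preimage of $A$ in $X'$ is
$$\sum_\phi\phi^*1_R\cup\phi^*\kappa=0.$$
Since $j$ is a unit, $[t]$ vanishes on the preimage of $A_0$. ∎

### 5.2. Removing ramification

**Proposition 5.3.** *For every $x\in X$, every finite Galois extension $E/H(x)$ is dominated at $x$ by a finite étale cover of $X$.*

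*Proof.* If $x$ is classical, then $H(x)=\mathbb C_p$ and there is nothing to prove. Otherwise $H(x)$ is a completion of the function field of $X$. By Krasner's lemma, $E$ is the splitting field over $H(x)$ of a polynomial with coefficients in the function field. The splitting field of this polynomial over the function field defines a possibly ramified Galois cover $Z\to X$, say of degree $m$. Every point of $Z$ above $x$ has completed residue field isomorphic to $E$.

Let $b_1,\dots,b_s$ be the branch points, with local parameters $t_i$. Choose disjoint open discs $B_i$ around them which do not contain $x$. Take them so small that $Z|_{B_i}$ is a disjoint union of Kummer covers $t_i^{1/m_i}$, with $m_i\mid m$.

Proposition 5.2 and a fibre product give annuli $A_i=\{r_i'<|t_i|<r_i\}\subset B_i$ and a finite étale cover $X'\to X$ such that each $t_i$ is an $m$-th power above $A_i$. Then $Z'=Z\times_XX'$ is a trivial cover of the preimage in $X'$ of each $A_i$.

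Let $X'_{\rm in}$ and $X'_{\rm out}$ be the preimages in $X'$ of
$$\bigcup_i\{|t_i|<r_i\}\qquad\text{and}\qquad X\setminus\bigcup_i\{|t_i|\le r_i'\}.$$
They form an open cover of $X'$. The cover $Z'$ is étale over $X'_{\rm out}$ and trivial over $X'_{\rm in}\cap X'_{\rm out}$. Glue $Z'|_{X'_{\rm out}}$ to the trivial cover of $X'_{\rm in}$ of degree $m$.

This gives a finite étale cover $Y\to X'\to X$. Above $x$ it agrees with $Z'$, so it dominates $E$ at $x$. ∎

### 5.3. Proof of Theorem C(2)

Let $X$ now be a hyperbolic curve over a finite extension $K$ of $\mathbb Q_p$.

Suppose first that $X$ is projective. We may assume that $x$ has rank one. Choose a point $x'$ of $X_{\mathbb C_p}^{\rm an}$ above $x$. The field $H(x')$ is the completion of a compositum $H(x)\overline K$, so $G_{x'}=\ker(G_x\to G_K)$. Also $\pi_1(X_{\mathbb C_p})=\ker(\pi_1(X)\to G_K)$. Hence
$$\ker\big(G_x\to\pi_1(X)\big)=\ker\big(G_{x'}\to\pi_1(X_{\mathbb C_p})\big).$$
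This group is trivial by Proposition 5.3 and $(\ast)$.

If $X$ is affine, choose a connected finite étale cover $X_1$ whose smooth compactification $\overline X_1$ has genus $\ge2$ over its field of constants. Choose $x_1$ above $x$. The kernel of $G_x\to\pi_1(X)$ lies in $G_{x_1}$ and maps trivially to $\pi_1(\overline X_1)$. So it is trivial by the projective case. ∎

Together with Corollary 2.2, this completes the proofs of Theorems C and D.

## 6. The monodromy theorems

### 6.1. The main cases

Let $\mathbb L$ be a de Rham $\mathbb Q_p$-local system on a smooth rigid space $X$. The local theorem gives a surjective étale map $\mathcal U\to X$ on which $\mathbb L$ is pointwise semistable.

Suppose that $Y\to X$ splits $\mathcal U$. Every classical point $y$ of $Y$ then maps over $X$ to a classical point $u$ of $\mathcal U$. The representation $\mathbb L_y$ is a restriction of $\mathbb L_u$, so it is semistable.

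Theorem D therefore proves Theorem A(1), Theorem A(2) in genus $\ge2$, and Theorem B. ∎

### 6.2. Solvable monodromy and genus at most one

From now on $[K:\mathbb Q_p]<\infty$, $X$ is smooth and projective, and $\mathbb L$ has a lattice. We may freely pass to finite étale covers and enlarge $K$. So we may assume that $X$ is geometrically connected and has a $K$-point $x_0$ with $\mathbb L_{x_0}$ semistable. Write $\pi_1(X)=\Delta\rtimes G_K$, and let $\rho$ be the representation corresponding to $\mathbb L$.

We use the *rigidity theorem* of Liu and Zhu [LZ, Theorems 1.3 and 1.5]: a local system on $X$ that is de Rham at one classical point is de Rham, with constant Hodge–Tate weights.

**Lemma 6.1.** *Let $E/\mathbb Q_p$ be finite, and let $\chi:\Delta\to1+p^2\mathcal O_E$ be a continuous $G_K$-invariant character. Let $\tilde\chi$ be its extension to $\pi_1(X)$ that is trivial on $G_K$. Then $\tilde\chi$ is unramified at every classical point.*

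*Proof.* The stalk at $x_0$ is trivial. By rigidity, every classical stalk is Hodge–Tate with all weights zero. By Sen's theorem, inertia acts on it with finite image. But $1+p^2\mathcal O_E$ is torsion-free. ∎

**Lemma 6.2.** *If $\rho(\Delta)$ is virtually solvable, then $\mathbb L$ becomes pointwise semistable on a finite étale cover.*

*Proof.* By the Lie–Kolchin theorem, after passing to a cover we may assume that $\Delta$ acts triangularly over a finite extension $E/\mathbb Q_p$, with diagonal characters $\chi$ taking values in $1+p^2\mathcal O_E$. After enlarging $K$, each $\chi$ is $G_K$-invariant.

The socle filtration of $\rho\otimes E$ as a representation of $\Delta$ is stable under $\pi_1(X)$. Its graded pieces are direct sums of representations $\tilde\chi\otimes W$, where $W$ is a $G_K$-subquotient of $\mathbb L_{x_0}\otimes E$. These are pointwise semistable by Lemma 6.1.

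Finally, a de Rham representation which is a successive extension of semistable representations is semistable. Indeed, it is potentially semistable by [Be], and inertia acts on $D_{\rm pst}$ both unipotently and with finite image. ∎

A curve of genus $\le1$ has abelian $\Delta$. This completes the proof of Theorem A(2).

### 6.3. Proof of Theorem A(3)

**Products.** Abelian varieties are covered by Lemma 6.2, and curves by Theorem A(2). It suffices to pass from $X_1$ and $X_2$ to $X=X_1\times X_2$.

Write $x_0=(x_1,x_2)$, so that $\pi_1(X)=(\Delta_1\times\Delta_2)\rtimes G_K$. Restrict $\mathbb L$ to $X_1\times\{x_2\}$, to $\{x_1\}\times X_2$, and to $x_0$. Pull these restrictions back to $X$ along the projections, and call the resulting representations $\rho_1$, $\rho_2$ and $\rho_0$. For $\gamma=\delta_1\delta_2g$ we have
$$\rho(\gamma)=\rho(\delta_1g)\,\rho(g)^{-1}\rho(\delta_2g)=\rho_1(\gamma)\,\rho_0(\gamma)^{-1}\rho_2(\gamma).$$
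So the matrix coefficients of $\rho$ are linear combinations of those of $\sigma=\rho_1\otimes\rho_0^\vee\otimes\rho_2$. Hence $\rho$ is a subquotient of a direct sum of copies of $\sigma$. On a product of suitable finite étale covers of $X_1$ and $X_2$, the local system $\sigma$ is pointwise semistable, and therefore so is $\rho$.

**Rank at most two.** By Lemma 6.2, we may assume that the rank is two and that the Zariski closure of $\rho(\Delta)$ contains $\mathrm{SL}_2$. After passing to a cover, $\rho\equiv1\pmod{p^3}$. Then $\det\rho|_\Delta$ has a unique square root $\chi$ with values in $1+p^2\mathbb Z_p$, and $\chi$ is $G_K$-invariant.

By Lemma 6.1 we may replace $\rho$ by $\rho\otimes\tilde\chi^{-1}$. Now $\rho(\Delta)$ is torsion-free and Zariski dense in $\mathrm{SL}_2$.

Fix an isomorphism $\overline{\mathbb Q}_p\cong\mathbb C$. By Corlette and Simpson [CS, Theorem 2 and §8], a Zariski dense representation $\pi_1^{\rm top}(X(\mathbb C))\to\mathrm{SL}_2(\mathbb C)$ satisfies one of the following.

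*(i) Its projectivization factors through a map to an orbicurve.* Stein factorization gives a map $f:X\to C$ onto a smooth projective curve, with connected fibres. Since $\rho(\Delta)$ is torsion-free, $\rho|_\Delta$ is trivial on the general fibre. It therefore factors through the orbifold fundamental group of $C$. It also kills the finite order generators at the orbifold points, so it factors through $\pi_1(C_{\overline K})$.

After enlarging $K$, the map $f$ is defined over $K$. The surjection $\pi_1(X)\to\pi_1(C)$ has the same kernel as its geometric version. So $\mathbb L=f^*\mathbb L'$ for some local system $\mathbb L'$ on $C$, which is de Rham by rigidity. Theorem A(2) applies to $\mathbb L'$.

*(ii) On a finite étale cover, it is a direct factor of the first cohomology of an abelian scheme $a:\mathcal A\to X$.* Pass to this cover, and enlarge $K$ so that $\mathcal A$ is defined over $K$. Put $\mathbb M=R^1a_*\mathbb Q_p$ and $W=\operatorname{Hom}_\Delta(\mathbb M,\mathbb L)$.

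Then $W$ is a nonzero $G_K$-subrepresentation of $\operatorname{Hom}(\mathbb M_{x_0},\mathbb L_{x_0})$. It is de Rham, so after enlarging $K$ it is semistable. Since $\rho|_\Delta$ is irreducible, the evaluation map $\mathbb M\otimes W\to\mathbb L$ is surjective.

Choose $N\ge3$ prime to $p$, and pass to the finite étale cover trivializing $\mathcal A[N]$. By Raynaud's criterion [SGA7, IX, 4.7], the fibre of $\mathcal A$ at every classical point has semistable reduction. So $\mathbb M$ is pointwise semistable, and hence so is $\mathbb L$. ∎
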